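\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{emp}[theorem]{}
\numberwithin{equation}{theorem}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\p}{\mathfrak p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
Let $S$ be a nonempty open subscheme of the spectrum of the ring of integers of a number field $K$, and let $X/S$ be smooth and surjective with geometrically irreducible generic fiber. We prove that $X$ has an integral point over a finite extension of $K$ ramified at no more than five points of $S$. The bound is independent of $K$, $S$ and $X$, and the point can be required to satisfy local conditions as in the theorem of Moret-Bailly. This is a number field counterpart of Tamagawa's theorem on finite \'etale quasi-sections, whose literal analogue is false over $\Z$.

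We show also that $X$ acquires a finite \'etale quasi-section over a quadratic extension of $K$. Applications are given to algebraic points on arbitrary varieties, to smooth hyperplane sections over rings of integers, and to curves with everywhere good reduction.

\medskip\noindent
{\tiny KEYWORDS.} Skolem problem, Local-Global Principle, Quasi-section, Restricted ramification, Discriminant, Weighted sieve, Bertini-type theorem.

\smallskip\noindent
{\tiny MATHEMATICS SUBJECT CLASSIFICATION: 11G35, 14G25, 11N36, 11R32.}
\end{abstract}

\title{Finite quasi-sections ramified at five primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $K$ be a number field, and let $S=\Spec R$ be a nonempty open subscheme of $\Spec\cO_K$. Let $X\to S$ be smooth, separated, surjective and of finite type, with geometrically irreducible generic fiber. By Rumely's Local-Global Principle \cite{Rum}, $X$ has a point with values in the integral closure $R_L$ of $R$ in some finite extension $L/K$. We prove that $L$ can be chosen ramified at no more than five points of $S$. The argument, outlined in \ref{method}, turns this into a problem on discriminants of polynomials of large degree. We first state the theorem in full and describe what follows from it.

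We identify the closed points of $S$ with finite places of $K$. For such a place $v$, we denote by $K_v^\nr$ the maximal unramified extension of the completion $K_v$, and by $\cO_v^\nr$ its valuation ring.

\bigskip\noindent
{\bf A. Integral points with little ramification.} The following data are called incomplete Skolem data in \cite{MB}, 1.2.

\begin{definition}\label{datum}
A \emph{Skolem datum} over $S$ consists of:
\begin{enumerate}[\rm (i)]
\item a separated surjective morphism of finite type $X\to S$, with $X$ irreducible and $X_K$ geometrically irreducible;
\item a finite set $\Sigma$ of places of $K$ outside $S$, such that some place $v_0$ lies neither in $\Sigma$ nor in $S$;
\item for each $v\in\Sigma$, a finite Galois extension $L_v/K_v$ and a nonempty Galois-stable open set $\Omega_v\subseteq X(L_v)$ of smooth points.
\end{enumerate}
A \emph{solution} is a closed point $x$ of $X_K$, with residue field $L$, which extends to an $S$-morphism $\Spec R_L\to X$, and such that for all $v\in\Sigma$, every $\overline K_v$-point of $X$ above $x$ lies in $\Omega_v$.
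\end{definition}

\begin{emp}\label{MBthm}
Moret-Bailly proved that \emph{every Skolem datum has a solution} (\cite{MB}, Th\'eor\`eme 1.3).
\end{emp}

When $X/S$ is smooth, one can use \ref{MBthm} to make $L$ unramified at finitely many primes chosen in advance, but it says nothing about the others. Over an affine curve over a finite field, Tamagawa showed that all ramification can be avoided (\cite{Tam}, Theorem (0.1)). Gabber, Liu and Lorenzini consider the same problem over number rings in \cite{GLL}, 6.7, where they record an example of Buzzard: the quadric defined by the lattice $E_8$ is smooth and projective over $\Z$ and has no real point. Some prime must then ramify. Our main theorem bounds the number of primes needed.

\medskip\noindent
{\bf Theorem \ref{main}.} {\em Consider a Skolem datum over $S$ such that $X_K$ is smooth and $X(\cO_v^\nr)\ne\emptyset$ for all closed points $v\in S$. Then there exist a solution $x$, with residue field $L$, and a set $T$ of at most five closed points of $S$, such that:
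\begin{enumerate}[\rm (1)]
\item $L/K$ is unramified over $S\setminus T$;
\item there is an extension $K'/K$ of degree at most $2$, unramified over $S\setminus T$, such that $LK'/K'$ is unramified at all primes above $S$.
\end{enumerate}
Moreover, $x$ can be taken in any given dense open subset of $X_K$, and $T$ can be taken disjoint from any given finite set.}

\medskip
Both hypotheses hold when $X\to S$ is smooth. To our knowledge, no bound independent of $X$ was known, even for curves over $\Q$. The closest result is that of Bary-Soroker and Schlank (\cite{BS}, Theorem 1.4) on the fibers of a cover of $\mathbb P^1_\Q$. Their bound depends on the branch locus, and it leaves aside the primes which ramify in every fiber.

We do not know the best constant in Theorem \ref{main}, which lies between $1$ and $5$. We also do not decide the question, asked in \cite{GLL}, 6.7, of whether $T$ can be taken empty for smooth projective $X/\cO_K$ when $K$ has an infinite unramified extension.

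\bigskip\noindent
{\bf B. \'Etale quasi-sections.} As in \cite{Tam}, a \emph{finite \'etale quasi-section} of $X\to S$ is an $S$-morphism to $X$ from a nonempty finite \'etale $S$-scheme. It need not be an immersion. Tamagawa's conclusion holds over number rings after a quadratic base change, and Buzzard's example shows that this degree is the least possible.

\medskip\noindent
{\bf Corollary \ref{quadratic}.} {\em Let $X\to S$ be smooth, separated, surjective and of finite type, with geometrically irreducible generic fiber. Then $X\times_S\Spec R_{K'}\to\Spec R_{K'}$ has a finite \'etale quasi-section for some extension $K'/K$ of degree at most $2$.}

\bigskip\noindent
{\bf C. Algebraic points on varieties.} If a variety over $K$ has no $K_v^\nr$-point, then $v$ ramifies in the residue field of each of its closed points. Up to five primes, this is the only constraint.

\medskip\noindent
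{\bf Corollary \ref{varieties}.} {\em Let $V/K$ be a smooth geometrically irreducible variety, and let $T_0$ be the finite set of primes $v$ such that $V(K_v^\nr)=\emptyset$. The closed points of $V$ whose residue field is ramified at no more than five primes outside $T_0$ are Zariski dense.}

\bigskip\noindent
{\bf D. A Bertini theorem.} A smooth projective $S$-scheme need not have any smooth hypersurface section over $S$ (examples of Fakhruddin, in \cite{Poo2}, 5.14 and 5.15). Such sections exist after a finite extension \cite{Aut}, and after an \'etale one in the function field case \cite{Tam}. We show in \ref{bertini} that over number rings an extension ramified at five primes suffices. Likewise, curves of genus $g$ with everywhere good reduction over a field ramified at no more than five primes are dense in moduli (\ref{curves}).

\bigskip\noindent
{\bf E. Method of proof.}

\begin{emp}\label{method}
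We choose a curve $C$ in $X_K$ and a map $C\to\mathbb P^1_K$ which has, at each place, at least one fiber with the required local properties. This reduces Theorem \ref{main} to the existence of a monic polynomial $F$ which is comaximal with a given polynomial $G$, has its roots in given local open sets, and has a discriminant with few prime factors (Theorem \ref{poly}).

The degree $n$ of $F$ is large and depends on $X$, so we need a bound on the number of prime factors which is independent of $n$. We let $F$ run through a box in a residue class modulo $G$. If the box has $\mathcal N$ elements, the discriminants have norm about $\mathcal N^2$. The main estimate, Theorem \ref{level}, says that their divisibility is equidistributed to moduli as large as $\mathcal N^{0.495}$. The ratio of the two exponents is close to $4$ for all large $n$, and Richert's weighted sieve \cite{Ric} then yields five primes.

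Discriminants of monic integer polynomials of degree $n$ were sieved by Fourier analysis in \cite{AG}, with the bound $2n-3$ on the number of prime factors; see \cite{TT} for cubic and quartic fields. We use instead the geometry of numbers. Having double roots at given points modulo given primes is a lattice condition, and we bound the total error by counting the pairs formed by such a lattice and one of its short vectors. A short vector is a polynomial, and if it is separable it usually lies in very few lattices. Most of the work concerns the lattices whose short vectors share a multiple root in characteristic zero.
\end{emp}

Sections \ref{sec.lattices} and \ref{sec.level} contain the main estimate, and section \ref{sec.poly} the sieve. Theorem \ref{main} is proved in section \ref{sec.main}, and its consequences in section \ref{sec.appl}.

\tableofcontents

\section{Lattices of polynomials with prescribed double roots}\label{sec.lattices}

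We introduce in \ref{setup} the family of polynomials to be sieved, and in \ref{points} the lattices which detect the prime factors of their discriminants. The main result of this section is Proposition \ref{average}.

\begin{emp}\label{setup}
Let $d:=[K:\Q]$. Let $m$ be a positive integer divisible by $2$ and by the discriminant of $K$, and set $A:=\cO_K[1/m]$. Fix monic polynomials $G,F_1\in A[t]$ which generate the unit ideal. Set $n:=\deg F_1$ and $N:=n-\deg G$. We assume that $\deg G\ge1$, that $N$ is even, and that $N\ge100\deg G$.

Let $\Gamma$ be the group of polynomials in $\cO_K[t]$ of degree less than $N$. It is free of rank $M:=dN$. Fix a $\Z$-basis of $\cO_K$. For $a\in K[t]$, let $|a|$ be the largest absolute value of a coordinate of a coefficient of $a$. For a large integer $H$, set
$$\cB:=\{a\in\Gamma\mid |a|\le H\},\qquad B:=H^{1-1/(4M)},\qquad D:=H^{0.495M}.$$
Suppose given, for each $H$, a unit $\alpha\in A^*$ of height $H^{O(1)}$. Set
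$$F_a:=F_1+\alpha Ga\qquad(a\in\Gamma).$$
This polynomial is monic of degree $n$, and comaximal with $G$. We assume that $\disc F_a\ne0$ for all $a\in\cB$, and we denote by $\Delta(a)$ the index of $(\disc F_a)A$ in $A$.

Implied constants may depend on $K$, $m$, $G$, $F_1$, on the exponent bounding the height of $\alpha$, and on an arbitrarily small $\eps>0$. The word \emph{bounded} has the same meaning. We write $\omega(q)$ for the number of distinct prime factors of $q$. We will often use the divisor bound: if $\gamma\in K^*$ has height $H^{O(1)}$ and fails to be a unit at exactly $j$ primes, then $C^j\ll H^\eps$ for any bounded $C$.
\end{emp}

\begin{emp}\label{points}
A closed point $y$ of $\Spec A[t]$ is an ideal $(\p,P)$, with $P$ monic and irreducible modulo $\p$. Let $\Nm(y)$ be the cardinality of its residue field. We say that $f\in A[t]$ is \emph{singular} at $y$ when $f\in(\p,P^2)$. Then $f$ and $f'$ vanish at $y$. Let $\Sing(f)$ be the set of such points. A monic $f$ has a singular point above $\p$ if and only if $\p$ divides $\disc f$. By the divisor bound,
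\begin{equation}\label{subsets}
\Sing(F_a)\text{ has }O(H^\eps)\text{ subsets, for all }a\in\cB.
\end{equation}

Let $W$ be a finite set of closed points. Set $\Nm(W):=\prod_{y\in W}\Nm(y)$, and
$$\Lambda_W:=\{a\in\Gamma\mid W\subseteq\Sing(a)\},\qquad \cA_W:=\{a\in\Gamma\mid W\subseteq\Sing(F_a)\}.$$
If $G$ vanishes at a point of $W$, then $\cA_W$ is empty. In all cases, $\cA_W$ is empty or is a coset of the lattice $\Lambda_W$. Let $\rho(W)$ be its density in $\Gamma$, and set
$$r(W):=\#(\cA_W\cap\cB)-\rho(W)\#\cB.$$
Since $\alpha$ is a unit of $A$, $\rho(W)$ does not depend on $\alpha$. It is multiplicative over distinct residue characteristics.

We call $W$ \emph{simple} when $\Nm(W)$ is squarefree. Then $\Lambda_W$ has index $\Nm(W)^2$ in $\Gamma$. There are at most $d^{\omega(q)}q$ simple sets of norm $q$. For $W$ simple, let $s(W)$ be the number of $a\in\Lambda_W$ with $|a|\le B$, and set
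$$r^*(W):=\min\bigl\{(H/B)^{M-1}s(W),\ \#(\cA_W\cap\cB)+\rho(W)\#\cB\bigr\}.$$
\end{emp}

\begin{lemma}\label{coset}
Let $W$ be simple, and let $\widetilde W\supseteq W$ be finite. Then $|r(\widetilde W)|\ll r^*(W)$.
\end{lemma}

\begin{proof}
The bound by the second term of the minimum holds because $\cA_{\widetilde W}\subseteq\cA_W$. For the first, we can assume that $\cA_{\widetilde W}\neq\emptyset$. Let $\lambda_1\le\dots\le\lambda_M$ be the successive minima of $\Lambda_{\widetilde W}$. In a reduced basis of this lattice, a translate of the cube of side $2H+1$ lies in a box with sides $O(H/\lambda_i)$. Davenport's lemma \cite{Dav} gives
$$|r(\widetilde W)|\ll\sum_{j=0}^{M-1}\frac{H^j}{\lambda_1\cdots\lambda_j}\le(H/B)^{M-1}\sum_{j=0}^{M-1}\frac{B^j}{\lambda_1\cdots\lambda_j}.$$
The lattice $\Lambda_{\widetilde W}\subseteq\Lambda_W$ has $\gg\prod_i\max(1,B/\lambda_i)$ vectors with $|a|\le B$. Hence each term of the last sum is $O(s(W))$.
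\end{proof}

\begin{proposition}\label{average}
Keep the notation in {\rm\ref{setup}}. Summing over the simple sets $W$ with $\Nm(W)\le D$, we have
$$\sum_W r^*(W)\ll H^{M-1/(4M)+\eps}.$$
\end{proposition}

The proof is given in \ref{proof.average}, after three lemmas. Until then, $W$ denotes a simple set with $\Nm(W)\le D$.

\begin{emp}\label{normalized}
Using the finiteness of the class group and Dirichlet's unit theorem, we choose for each nonzero polynomial of $K[t]$ of degree less than $N$, taken up to scalars, a representative $b\in\cO_K[t]$ with two properties. Its content ideal has bounded norm, and for each complex embedding $\sigma$, the largest coefficient of $b^\sigma$ has absolute value $\asymp|b|$. For the constants we choose $b=1$. These representatives are called \emph{normalized}. There are $O(U^{d(k+1)})$ of them with degree $k$ and $|b|\le U$.

Let $b$ be normalized, and suppose that $0\ne b^ic\in\Gamma$ with $c\in K[t]$ and $i\in\{1,2\}$. By Gauss's lemma, $c$ has bounded denominators. By Gelfond's inequality at each embedding, $|c|\ll|b^ic|/|b|^i$. In particular, there is a constant $C_0$ such that every normalized factor $b_1$ of $b$ satisfies $|b_1|\le C_0|b|$.

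Let $V(b)$ be the set of closed points of $\Spec A[t]$ where $b$ vanishes. It contains a bounded number of points of any given prime norm. Thus, for a bounded $C$,
\begin{equation}\label{oncurve}
V(b)\text{ has at most }C^{\omega(q)}\text{ simple subsets of norm }q.
\end{equation}
When $b$ is squarefree, we call $a\in\Gamma$ \emph{$b$-general} if $a\ne0$, $b^2$ divides $a$ in $K[t]$, and every multiple root of $a$ is a root of $b$.
\end{emp}

\begin{lemma}\label{general}
For each $W$, there is a squarefree normalized polynomial $b_W$, with $\deg b_W\le N/2-1$ and $|b_W|\ll B^{1/2}$, such that $\Lambda_W$ contains $\gg s(W)$ elements $a$ which are $b_W$-general and satisfy $|a|\ll B$.
\end{lemma}

\begin{proof}
Call $a\in\Lambda_W$ short if $|a|\le B$. Since $[\Gamma:\Lambda_W]\le D^2<B^M$, the pigeonhole principle gives a nonzero short vector. Let $E\subseteq K[t]$ be the $K$-span of the short vectors, and let $h$ be the greatest common divisor of its elements. Let $b_W$ be the normalized product of the irreducible polynomials whose square divides $h$. The bounds on $b_W$ follow from \ref{normalized} and from the parity of $N$.

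The linear system $h^{-1}E$ has no base point, and $K$ has characteristic zero. Its general member is therefore separable and prime to $h$. Taking a product of a leading coefficient, a discriminant and a resultant, we get a nonzero homogeneous polynomial function $\Psi$ on $E$, of bounded degree, such that $a\in E\cap\Gamma$ is $b_W$-general whenever $\Psi(a)\ne0$.

Choose a basis of $E$ made of short vectors. Some combination $a_0$ of them with bounded integer coefficients has $\Psi(a_0)\ne0$. For each short $a$, the polynomial $j\mapsto\Psi(a+ja_0)$ is then nonzero, so it does not vanish at some bounded integer $j=j(a)$. The map $a\mapsto a+j(a)a_0$ has fibers of bounded size, and the lemma follows.
\end{proof}

\begin{lemma}\label{pairs}
Let $b$ be normalized of degree $k$, and let $1\le Z\le H^{O(1)}$. Summing over the sets $W$ such that $b_W=b$ and $\Nm(W\cap V(b))\le Z$, we have
$$\sum_W s(W)\ll H^\eps Z\,(B/|b|^2)^{d(N-2k)}.$$
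\end{lemma}

\begin{proof}
By \ref{general}, it suffices to count the pairs $(a,W)$ where $a$ is $b$-general, $|a|\ll B$, and $W\subseteq\Sing(a)$. By \eqref{oncurve}, there are $O(ZH^\eps)$ choices for $W\cap V(b)$.

Fix $a$, and let $\kappa(a)$ be the norm of its content ideal. The polynomial $\gcd(a,a')$ divides $b^N$ in $K[t]$. By Cramer's rule, there is a nonzero $\gamma\in\cO_K$ of height $H^{O(1)}$ such that $\gamma b^N\in(a,a')\cO_K[t]$. The points of $\Sing(a)\setminus V(b)$ therefore lie above primes $\p$ dividing $\gamma$. Above such a prime, at most $N$ of them have prime norm, unless $\p$ divides the content of $a$, in which case at most $\Nm\p$ of them do. This leaves $O(H^\eps\kappa(a))$ choices for $W\setminus V(b)$.

It remains to sum $\kappa(a)$. Set $j:=N-2k\ge2$ and $B_1:=B/|b|^2$. By \ref{normalized}, a fixed multiple of $a$ has the form $b^2c$, with $c\in\cO_K[t]$ nonzero, $\deg c<j$, $|c|\ll B_1$, and $\kappa(a)\ll\kappa(c)$. For an ideal $\mathfrak c$ of $\cO_K$, the number of such $c$ with coefficients in $\mathfrak c$ is $O((B_1^d/\Nm\mathfrak c)^j)$, and it is zero unless $\Nm\mathfrak c\ll B_1^d$. Hence
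$$\sum_a\kappa(a)\ll B_1^{dj}\sum_{\Nm\mathfrak c\ll H^d}(\Nm\mathfrak c)^{1-j}\ll B_1^{dj}\log H.\qedhere$$
\end{proof}

Lemma \ref{pairs} is too weak when a large part of $W$ lies on a curve $V(b)$ of small height. We call $W$ \emph{exceptional} if there is an irreducible normalized $b$ of degree $k$, with $1\le k\le N/2-1$, such that
\begin{equation*}
|b|\le C_0H^{1/4}\qquad\text{and}\qquad\Nm(W\cap V(b))>H^{3dk/2}.
\end{equation*}

\begin{lemma}\label{exceptional}
The sum of $r^*(W)$ over the exceptional sets $W$ is $O(H^{M-1/4+\eps})$.
\end{lemma}

\begin{proof}
We use the second term in the definition of $r^*$. For given $k$, there are $O(H^{d(k+1)/4})$ choices of $b$. Fix one of them, and write $W_1:=W\cap V(b)$.

We have $\rho(W)\le\Nm(W)^{-2}$. By \eqref{oncurve}, the sum of $\Nm(W_1)^{-2}$ is $O(H^{-3dk/2+\eps})$, and the sum of $\Nm(W\setminus W_1)^{-2}$ is $O(H^\eps)$. After summing over $b$, the terms $\rho(W)\#\cB$ contribute $O(H^{M-d+\eps})$.

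For the terms $\#(\cA_W\cap\cB)$, it suffices by \eqref{subsets} to count the $a\in\cB$ which lie in $\cA_{W_1}$ for some simple $W_1\subseteq V(b)$ of norm greater than $H^{3dk/2}$. We claim that, for fixed $b$, their number is $O(H^{M-3dk/4+\eps})$. Summing over $b$ will give $O(H^{M-d(2k-1)/4+\eps})$, as desired.

The $a$ such that $b$ divides $F_a$ form an empty set or an affine subspace of codimension $dk$. There are $O(H^{M-dk})$ of them in $\cB$, and we discard them. Let
$$\Gamma_b:=\{bu\mid u\in\cO_K[t],\ \deg u<k\}\subseteq\Gamma.$$
A coset of $\Gamma_b$ which meets $\cB$ has $\gg(H/|b|)^{dk}$ elements of size $O(H)$. So $O(H^{M-3dk/4})$ cosets meet $\cB$. On each coset, the set of common zeros of $b$ and $F_a$ is constant, and it contains $W_1$. The resultant of $b$ and $F_a$ is nonzero, so the divisor bound leaves $O(H^\eps)$ possible sets $W_1$ for each coset.

To prove the claim, we show that a coset contains at most one element of $\cA_{W_1}\cap\cB$. Otherwise $\Lambda_{W_1}$ contains an element $bu\ne0$ of $\Gamma_b$ with $|u|\ll H/|b|$. Both $b$ and $(bu)'$ vanish on $W_1$, hence so does $b'u$. As $b$ is irreducible and $\deg u<k$, the resultant of $b$ and $b'u$ is nonzero. Its norm is divisible by $\Nm(W_1)$, so that
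$$\Nm(W_1)\ll\bigl(|b|^{2k-2}\,|b'u|^k\bigr)^d\ll H^{d(3k-1)/2}.$$
This is impossible for $H$ large.
\end{proof}

\begin{emp}\label{proof.average}
{\it Proof of Proposition {\rm\ref{average}}.}
By \ref{exceptional}, we need only consider the sets $W$ which are not exceptional. For these we use $r^*(W)\le(H/B)^{M-1}s(W)$. By \ref{pairs} with $Z=1$, those with $b_W=1$ contribute
$$\ll H^\eps(H/B)^{M-1}B^M=H^{M-1/(4M)+\eps}.$$
Since $(H/B)^{M-1}\le H^{1/4}$, it now suffices to show that the sum of $s(W)$ over the remaining sets is $O(H^{M-1/2+\eps})$.

Fix $k=\deg b_W$, with $1\le k\le N/2-1$, and a dyadic range $|b_W|\asymp H^\tau$, with $0\le\tau\le1/2$. Summing \ref{pairs} over $b$, we find that the sets with $\Nm(W\cap V(b_W))\le Z$ contribute $O(ZH^{d\Phi(\tau)+\eps})$, where
$$\Phi(\tau):=\tau(k+1)+(1-2\tau)(N-2k).$$
The function $\Phi$ is affine, with
$$\Phi(0)=N-2k,\qquad\Phi(\tfrac14)=\frac N2-\frac{3k-1}4,\qquad\Phi(\tfrac12)=\frac{k+1}2.$$

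Suppose that $|b_W|>H^{1/4}$. We take $Z=D\le H^{dN/2}$. On $[\frac14,\frac12]$ we have $\Phi\le N/2-1/2$, which gives the required bound.

Suppose that $|b_W|\le H^{1/4}$. Away from finitely many primes, $V(b_W)$ is the union of the sets $V(b_i)$, where the $b_i$ are the normalized irreducible factors of $b_W$. Since $W$ is simple and not exceptional, we can take $Z\ll H^{3dk/2}$. We have $\Phi(0)+3k/2\le N-1/2$ and $\Phi(\frac14)+3k/2\le7N/8-1/2$, and the required bound follows again. \qed
\end{emp}

\section{Divisibility of discriminants}\label{sec.level}

Keep the notation in \ref{setup}. In this section, $p$ denotes a rational prime not dividing $m$, and $q$ a squarefree integer prime to $m$. Let $g(q)$ be the density of the set of $a\in\Gamma$ such that $F_a$ has a singular point of characteristic $p$ for every $p\mid q$. The function $g$ is multiplicative and independent of $\alpha$. Let $\nu(p)$ be the number of primes of $K$ of norm $p$.

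\begin{theorem}\label{level}
We have $g(p)<1$ and $g(p)=\nu(p)/p+O(p^{-2})$. There is $\delta>0$ such that
$$\sum_{q\le D}\Bigl|\#\{a\in\cB\mid q\text{ divides }\Delta(a)\}-g(q)\#\cB\Bigr|\ll H^{M-\delta}.$$
\end{theorem}

Proposition \ref{average} deals with the simple sets. The others impose conditions of codimension two, which we control by Ekedahl's method (\cite{Eke}; see also \cite{Poo1}). Since $\alpha$ varies with $H$, we need the following uniform version.

\begin{lemma}\label{ekedahl}
Let $f_1,f_2\in\Z[z_1,\dots,z_M]$ be coprime over $\Q$, with bounded degrees and with coefficients of size $H^{O(1)}$. Assume that no prime greater than $H$ divides all the coefficients of $f_1$. Then there are $O(H^{M-1})$ points $z\in\Z^M$ with $|z|\ll H$ such that $f_1(z)$ and $f_2(z)$ have a common prime factor greater than $H$.
\end{lemma}

\begin{proof}
We can assume that $f_1$ is not constant. After a unimodular change of variables with bounded coefficients, its leading coefficient in $z_M$ is an integer $c\ne0$. A bounded number of primes greater than $H$ divide $c$. Modulo each of them, $f_1$ is a nonzero polynomial, so it vanishes at $O(H^{M-1})$ of our points.

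The resultant $f_0\in\Z[z_1,\dots,z_{M-1}]$ of $f_1$ and $f_2$ is nonzero and lies in $(f_1,f_2)$. It vanishes at $O(H^{M-2})$ of the points $z'=(z_1,\dots,z_{M-1})$. For any other $z'$, the integer $f_0(z')$ has a bounded number of prime factors greater than $H$. For each of these which does not divide $c$, a bounded number of values of $z_M$ make $f_1$ vanish modulo that prime.
\end{proof}

We call $p$ a \emph{multiple prime} of $a\in\Gamma$ when
$$\dim_{\mathbb F_p}A[t]/(p,F_a,F_a')\ge2.$$
This is the case if $\Sing(F_a)$ has a subset of characteristic $p$ which is not simple.

\begin{lemma}\label{multiple}
\begin{enumerate}[\rm (a)]
\item The set of $a\in\Gamma$ having $p$ as a multiple prime has density $O(p^{-2})$.
\item Let $1\le Z\le H^{1/2}$. There are $O(H^{M+\eps}/Z)$ elements $a\in\cB$ whose multiple primes have a product greater than $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
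View the polynomials $Q\in A[t]$ of degree less than $N$ as the points of the affine space of dimension $M$ over $\Z[1/m]$. Set $F:=F_1+GQ$. Let $Y$ be the closed subscheme where multiplication by $F'$ on $A[t]/(F)$, a free $\Z[1/m]$-module of rank $dn$, has corank at least $2$. Then $p$ is a multiple prime of $a$ if and only if $\alpha a$ lies in $Y$ modulo $p$.

A complex point of our affine space is a $d$-tuple of polynomials $F_\sigma=F_1^\sigma+G^\sigma Q_\sigma$, and the corank is $\sum_\sigma\deg\gcd(F_\sigma,F_\sigma')$. No $F_\sigma$ vanishes at a root of $G^\sigma$. At other points, prescribing one double root, one triple root or two double roots imposes two, three or four independent conditions on $Q_\sigma$. It follows that $Y_\Q$ has codimension at least $2$. The ideal of $Y$ therefore contains two polynomials $f_1,f_2$ with integer coefficients which are coprime over $\Q$. They have $O(p^{M-2})$ common zeros modulo $p$, and this proves (a).

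Substitute $Q=\alpha a$ in $f_1$ and $f_2$, and clear denominators by a power of $m$. The substitution is invertible over $\Z[1/m]$ and has height $H^{O(1)}$, so \ref{ekedahl} applies for $H$ large. Thus $O(H^{M-1})$ elements of $\cB$ have a multiple prime greater than $H$. For any other $a$ as in (b), some product $\ell$ of distinct multiple primes satisfies $Z<\ell\le H$. By (a), the number of such $a$ is
$$\ll H^M\sum_{Z<\ell\le H}C^{\omega(\ell)}\ell^{-2}\ll H^{M+\eps}/Z,$$
where $C$ is a bounded constant.
\end{proof}

\begin{emp}
{\it Proof of Theorem {\rm\ref{level}}.}
Let $\p$ be a prime of $A$, of norm $\ell\ge3$. Modulo $\p$, the polynomials $F_a$ take $\ell^N$ values. Let $P$ be monic and irreducible of degree $j\le n/2$ over $A/\p$. At most $\max(\ell^{N-2j},1)$ of these values are divisible by $P^2$. The number of inseparable values is therefore at most $\ell^N/(\ell-1)+2\ell^{n/2}<\ell^N$. By the Chinese Remainder Theorem, $g(p)<1$.

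For $a\in\Gamma$, the set $\Sing(F_a)$ has at most $dn$ points of characteristic $p$. So \ref{multiple} (a) implies that
\begin{equation}\label{nonsimple}
\sum\rho(W)\ll p^{-2},
\end{equation}
where $W$ runs through the sets of characteristic $p$ which are not simple. There are $\nu(p)p+O(1)$ points $y$ of norm $p$ where $G$ does not vanish, and each has $\rho(\{y\})=p^{-2}$. The estimate for $g(p)$ follows by inclusion-exclusion.

Let $q(W)$ denote the product of the distinct residue characteristics of the points of $W$. By inclusion-exclusion again, the sum in the theorem is at most $\sum_{q(W)\le D}|r(W)|$. Write $W=W'\sqcup W''$, where $W''$ is the part of $W$ lying above the primes $p$ with $p^2\mid\Nm(W)$. Then $W'$ is simple and $\Nm(W')\le D$. Set $\eta:=1/(8M(M+1))$.

Consider first the sets with $q(W'')\le H^\eta$. We can assume that $\cA_{W''}\neq\emptyset$. For each $p$, at most $2^{dn}p^M$ sets of characteristic $p$ have this property, so there are $O(H^{(M+1)\eta+\eps})$ choices for $W''$. By \ref{coset} and \ref{average}, these sets $W$ contribute $O(H^{M-1/(8M)+\eps})$.

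Consider now the sets with $q(W'')>H^\eta$. By \eqref{subsets} and \ref{multiple} (b), the sum of $\#(\cA_W\cap\cB)$ is $O(H^{M-\eta+\eps})$. By \eqref{nonsimple},
$$\sum\rho(W)\ll\sum_{q\le D}\frac{d^{\omega(q)}}q\sum_{\ell>H^\eta}\frac{C^{\omega(\ell)}}{\ell^2}\ll H^{-\eta+\eps}.$$
We can thus take $\delta:=\eta/2$. \qed
\end{emp}

\section{Polynomials with prescribed local roots}\label{sec.poly}

Let $m$ and $A$ be as in \ref{setup}, and let $\Sigma_m$ be the set of places of $K$ which are archimedean or divide $m$. The next theorem contains the case of Theorem \ref{main} where $X$ is an open subset of the affine line and $L_v=K_v$.

\begin{theorem}\label{poly}
Let $G\in A[t]$ be monic, and let $v_0\in\Sigma_m$. For each $v\in\Sigma_m\setminus\{v_0\}$, let $U_v\subseteq K_v$ be a nonempty open set. Then there exist a monic separable polynomial $F\in A[t]$ of positive degree and a set $T$ of at most five primes of $A$ such that:
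\begin{enumerate}[\rm (1)]
\item $F$ and $G$ generate the unit ideal of $A[t]$;
\item for all $v\in\Sigma_m\setminus\{v_0\}$, all the roots of $F$ in $\overline K_v$ lie in $U_v$;
\item $F$ is separable modulo each prime of $A$ outside $T$;
\item modulo each prime in $T$, $F$ has one double root, and its other roots are simple.
\end{enumerate}
\end{theorem}

\begin{emp}\label{linearsieve}
We recall the form of the linear sieve used in the proof (\cite{Iwa}, Theorem 1; \cite{FI}, Chapters 11 and 12). Consider a finite family of positive integers, of which $g(q)\mathcal N+r_q$ are divisible by $q$, for $q$ squarefree. Here $g$ is multiplicative and $0\le g(p)<1$. Assume that $\Pi(z):=\prod_{p<z}(1-g(p))$ satisfies
$$\Pi(z)=\frac c{\log z}\Bigl(1+O\Bigl(\frac1{\log z}\Bigr)\Bigr)$$
for some $c>0$. Let $\mathcal S$ be the number of members with no prime factor less than $z$. Let $s>0$, and let $\mathcal R$ be the sum of $|r_q|$ over the squarefree $q<z^s$ whose prime factors are less than $z$. Then, as $z\to\infty$, and with $\gamma$ denoting Euler's constant,
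\begin{align*}
\mathcal S&\ge\mathcal N\,\Pi(z)\bigl(2e^\gamma s^{-1}\log(s-1)-o(1)\bigr)-\mathcal R&&\text{for }2\le s\le4,\\
\mathcal S&\le\mathcal N\,\Pi(z)\bigl(2e^\gamma s^{-1}+o(1)\bigr)+\mathcal R&&\text{for }2/5\le s\le3.
\end{align*}
For $s<1$, the upper bound is obtained from the case $s=1$ by sifting only up to $z^s$.
\end{emp}

\begin{emp}
{\it Proof of Theorem {\rm\ref{poly}}.}
Replacing $G$ with $(tG)^2$, we can assume that $\deg G$ is positive and even. We first construct a family as in \ref{setup} whose members all satisfy (1) and (2). In this construction, $v$ runs through the nonempty set $\Sigma_m\setminus\{v_0\}$.

Apply \ref{MBthm} to $\Spec A[t,1/G]\to\Spec A$, with $L_v:=K_v$ and $\Omega_v:=U_v\setminus\{G=0\}$. The minimal polynomial of a solution lies in $A[t]$ and satisfies (1) and (2). Removing its roots from the sets $\Omega_v$ and repeating, we obtain as many distinct such polynomials as we wish. A product of them is a separable $F_0$ which satisfies (1) and (2), with $\deg F_0>\deg G$.

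Choose an even integer $k$ such that $N:=k\deg F_0-\deg G\ge100\deg G$. For $c\in K_v$ small, the polynomials $F_0+cG$ are pairwise coprime and have distinct roots, all in $U_v$. A product of $k$ of them is congruent to $F_0^k$ modulo $G$. Hence the set of $Q\in K_v[t]$ of degree less than $N$ such that $F_0^k+GQ$ has distinct roots, all in $U_v$, is nonempty. It is also open. By strong approximation away from $v_0$, some $Q_1\in A[t]$ lies in all these sets. Put $F_1:=F_0^k+GQ_1$, of degree $n=k\deg F_0$.

Let $\|\cdot\|_v$ be the absolute values normalized for the product formula, and let $d_v$ be the local degree at an archimedean place. By Dirichlet's theorem, the vectors $(\log\|\alpha\|_v)_{v\ne v_0}$, $\alpha\in A^*$, form a lattice of full rank. For each $H$ we can therefore choose $\alpha\in A^*$ with
$$\|\alpha\|_v\asymp1\quad(v\text{ finite}),\qquad\|\alpha\|_v\asymp H^{-d_v}\quad(v\text{ archimedean}),$$
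and with the implied upper bounds as small as we please. Then, for all $a\in\cB$, the polynomial $F_a=F_1+\alpha Ga$ has distinct roots, all in $U_v$. The hypotheses of \ref{setup} are thus satisfied. The coefficients of $F_a$ are bounded at each $v\ne v_0$, and by the product formula they have $\|\cdot\|_{v_0}\ll H^d$. It follows that
\begin{equation}\label{size}
\Delta(a)=\prod_{w\in\Sigma_m}\|\disc F_a\|_w\ll H^{2dn}\le H^{2.02M}.
\end{equation}

We now sieve the integers $\Delta(a)$, $a\in\cB$, setting $g(p):=0$ for $p\mid m$. Theorem \ref{level} and the prime ideal theorem show that \ref{linearsieve} applies. Let $z:=D^{1/4}$ and $y:=D^{9/10}$. Following Richert \cite{Ric}, give each $a$ such that $\Delta(a)$ has no prime factor less than $z$ the weight
$$w(a):=1-\frac57\sum_{\substack{p\mid\Delta(a)\\ p<y}}\Bigl(1-\frac{\log p}{\log y}\Bigr).$$
Apply the lower bound of \ref{linearsieve} to the whole family, with $s=4$. For $z\le p<y$, apply the upper bound to the members divisible by $p$, with $z^s=D/p$. The moduli occurring in the remainders are distinct and less than $D$, so the remainders add up to $O(H^{M-\delta})$ by \ref{level}. Partial summation over $p$ gives
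$$\sum_aw(a)\ge\frac{e^\gamma}2\,\#\cB\,\Pi(z)\Bigl(\log3-\frac57\int_{1/4}^{9/10}\frac{1-10u/9}{u(1-u)}\,du-o(1)\Bigr)-O(H^{M-\delta}).$$
The integral is at most $\log4$, and $\frac57\log4<1<\log3$. Since $w(a)\le1$, there are $\gg H^M/\log H$ elements $a$ with $w(a)>0$.

The prime factors of these $\Delta(a)$ are at least $z>H$. By \ref{multiple} (b) with $Z=H^{1/2}$, we can choose such an $a$ with no multiple prime, once $H$ is large. The primes $p\ge y$ have $1-\log p/\log y\le0$. Hence $w(a)>0$ and \eqref{size} give
$$\omega(\Delta(a))<\frac75+\frac{\log\Delta(a)}{\log y}\le1.4+\frac{2.02}{0.9\cdot0.495}+o(1)<6.$$
For each $p\mid\Delta(a)$, the algebra $A[t]/(p,F_a,F_a')$ has dimension $1$. So exactly one prime $\p$ above $p$ divides $\disc F_a$, and $\gcd(F_a,F_a')$ has degree $1$ modulo $\p$. We take $F:=F_a$, and let $T$ be the set of these primes $\p$. \qed
\end{emp}

\section{Existence of integral points}\label{sec.main}

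\begin{theorem}\label{main}
Consider a Skolem datum over $S$ such that $X_K$ is smooth and $X(\cO_v^\nr)\ne\emptyset$ for all closed points $v\in S$. Then there exist a solution $x$, with residue field $L$, and a set $T$ of at most five closed points of $S$, such that:
\begin{enumerate}[\rm (1)]
\item $L/K$ is unramified over $S\setminus T$;
\item there is an extension $K'/K$ of degree at most $2$, unramified over $S\setminus T$, such that $LK'/K'$ is unramified at all primes above $S$.
\end{enumerate}
Moreover, $x$ can be taken in any given dense open subset of $X_K$, and $T$ can be taken disjoint from any given finite set.
\end{theorem}

The proof is completed in \ref{proof.main}. When $\dim X_K=0$, we have $X_K=\Spec K$ and \ref{MBthm} suffices. We assume from now on that $\dim X_K>0$, and we fix a dense affine open subset $X^\circ$ of the given open subset of $X_K$.

Let $v$ be a place in $S\cup\Sigma$. We call a reduced finite subscheme of $X^\circ$ or of $X^\circ_{K_v}$ \emph{good at $v$} when all its $\overline K_v$-points lie in $\Omega_v$, if $v\in\Sigma$, or in $X(\cO_v^\nr)$, if $v\in S$. A closed point $x$ is good at $v\in S$ exactly when it is integral at the primes above $v$ and its residue field is unramified at $v$. Any closed point of $X^\circ$ is good at all but finitely many $v$.

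\begin{lemma}\label{curve}
There is a smooth geometrically irreducible closed curve $C^\circ\subseteq X^\circ$ which contains, for each $v\in S\cup\Sigma$, a closed point good at $v$.
\end{lemma}

\begin{proof}
For a closed point $v\in S$, choose a finite unramified extension $L_v/K_v$, with valuation ring $\cO_{L_v}$, such that $X(\cO_{L_v})\ne\emptyset$. Since $X_K$ is smooth and irreducible, the open set $\Omega_v:=X(\cO_{L_v})\cap X^\circ(L_v)$ is nonempty. We can move $v$ from $S$ to $\Sigma$, with this choice of $L_v$ and $\Omega_v$. A solution of the new datum is a solution of the old one which lies in $X^\circ$ and is good at $v$.

By \ref{MBthm}, there is then a solution $x_1\in X^\circ$. It is good outside a finite set of points of $S$. Moving these points to $\Sigma$, we find a solution $x_2\in X^\circ$ which is good at all of them. By Bertini's theorem with assigned base points (\cite{KA}, Theorems 1 and 7), general hypersurfaces of large degree through $x_1$ and $x_2$ cut out the desired curve.
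\end{proof}

The following lemma goes back to the method of \cite{MB}. We include its proof.

\begin{lemma}\label{local}
Let $C$ be a smooth projective geometrically connected curve of genus $g$ over a local field $k$ of characteristic zero. Let $k'/k$ be a finite Galois extension, and let $\Omega\subseteq C(k')$ be nonempty, open and Galois-stable. Call an effective divisor \emph{admissible} if it is reduced and its geometric points lie in $\Omega$. Let $\cM$ be an invertible sheaf of degree at least $2g+1$.
\begin{enumerate}[\rm (a)]
\item Some power $\cM^e$, $e\ge1$, has a section with admissible divisor.
\item For any such $e$ and all $j\ge1$, the sections of $\cM^{ej}$ with admissible divisor form a nonempty open set.
\end{enumerate}
\end{lemma}

\begin{proof}
By the implicit function theorem, the admissible divisors of degree $i$ form an open subset of $C^{(i)}(k)$. This subset is nonempty when $[k':k]$ divides $i$. Indeed, $\Omega$ has infinitely many free Galois orbits, because the points defined over a smaller field form a $k$-analytic submanifold of smaller dimension.

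Let $\mathcal W_i\subseteq\Pic^i_{C/k}(k)$ be the set of classes of admissible divisors of degree $i$. Suppose that $i,i'>2g$. Then $C^{(i)}\to\Pic^i_{C/k}$ is smooth, so $\mathcal W_i$ is open. An admissible divisor of degree $i$ can be moved slightly in its linear system so as to avoid a given finite set. Hence $\mathcal W_i+\mathcal W_{i'}\subseteq\mathcal W_{i+i'}$. Since $\Pic C$ injects in $\Pic_{C/k}(k)$, this proves (b).

Let $f:=[k':k]$. The set $U:=\mathcal W_{f\deg\cM}-f[\cM]$ is nonempty and open in the compact group $\Pic^0_{C/k}(k)$. Choose $u\in U$. The multiples of $u$ return arbitrarily close to $0$, so $u-ju\in U$ for some $j\ge2$. Then $0=(j-1)u+(u-ju)$ is a sum of $j$ elements of $U$, and (a) holds with $e=jf$.
\end{proof}

Let $C$ be the smooth projective completion of the curve $C^\circ$ of \ref{curve}. We call a divisor on $C$ or $C_{K_v}$ good at $v$ when it is reduced, lies in $C^\circ$, and is good at $v$ as a subscheme.

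\begin{proposition}\label{map}
There is a finite morphism $\varphi:C\to\mathbb P^1_K$ such that, for all $v\in S\cup\Sigma$, the set of points of $\mathbb P^1(K_v)$ whose fiber is good at $v$ is nonempty and open.
\end{proposition}

\begin{proof}
For each $v$, \ref{curve} provides a finite Galois extension $k'/K_v$ and a nonempty Galois-stable open subset of $C^\circ(k')$ made of points of $\Omega_v$, or of $X(\cO_v^\nr)$. Any good divisor is admissible for such a set. Thus \ref{local} holds with good divisors in place of admissible ones.

Choose a very ample sheaf $\cM$ on $C$ of degree at least $2g+1$. It has a section whose divisor is reduced and lies in $C^\circ$. This divisor is good at all but finitely many $v$. Applying \ref{local} (a) at the remaining places, and \ref{local} (b) at all places, we find a single integer $e$ such that for every $v\in S\cup\Sigma$, the sheaf $\cM^e$ has a section over $K_v$ with good divisor.

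Let $f_0$ be a section of $\cM^e$ over $K$ whose divisor is reduced and lies in $C^\circ$. This divisor is good outside a finite set of places. By weak approximation, there is a section $f_1$ over $K$ whose divisor is good at each place of this finite set, and which has no common zero with $f_0$. Set $\varphi:=(f_0:f_1)$. At each $v$, one of the fibers above $0$ and $\infty$ is good. Openness follows from the implicit function theorem.
\end{proof}

\begin{emp}\label{proof.main}
{\it Proof of Theorem {\rm\ref{main}}.}
Let $\varphi$ be as in \ref{map}. Choose a monic $G\in K[t]$ such that, above $\Spec K[t,1/G]$, the morphism $\varphi$ is \'etale and its source lies in $C^\circ$. Choose an integer $m$ as in \ref{setup}, divisible by the primes that $T$ must avoid, and so divisible that the following hold. We have $\Spec A\subseteq S$ and $G\in A[t]$; the restriction of $\varphi$ extends to a finite \'etale cover
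$$\mathcal C\longrightarrow\Spec A[t,1/G];$$
and the inclusion of $C^\circ$ in $X_K$ induces an $S$-morphism $\mathcal C\to X$.

The set $\Sigma_m$ contains $\Sigma$ and the place $v_0$ of \ref{datum} (ii). For $v\in\Sigma_m\cap(S\cup\Sigma)$, let $U_v\subseteq K_v$ be the set of points whose fiber is good at $v$. For the other places $v\ne v_0$ of $\Sigma_m$, let $U_v:=K_v$. Let $F$ and $T$ be given by Theorem \ref{poly}.

Let $\xi$ be a root of $F$, and set $L_0:=K(\xi)$. By \ref{poly} (1), $\xi$ defines a point of $\Spec A[t,1/G]$ with values in the integral closure $A_{L_0}$. A connected component of the pull-back of $\mathcal C$ to this point has the form $\Spec A_L$, where $L/L_0$ is unramified above $\Spec A$. Its generic point is a closed point $x$ of $C^\circ$ with residue field $L$, and $x$ is integral above $\Spec A$.

Let $v\in\Sigma_m\cap(S\cup\Sigma)$. By \ref{poly} (2), every conjugate of $x$ lies in a fiber which is good at $v$, so $x$ is good at $v$. It follows that $x$ is a solution, and that $L/K$ is unramified at the points of $S$ outside $\Spec A$. By \ref{poly} (3), $L_0/K$ is unramified over $\Spec A\setminus T$. This proves (1).

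Set $K':=K(\sqrt{\disc F})$. By \ref{poly} (2) and (3), $K'/K$ is unramified over $S\setminus T$. Let $\p\in T$. By \ref{poly} (4) and Hensel's lemma, an inertia group at $\p$ in the splitting field of $F$ moves at most two roots. It is therefore trivial or generated by a transposition, and it acts faithfully on $K'$.\footnote{This is the classical way of producing unramified extensions of quadratic fields \cite{Uch}. See \cite{KNS} for recent work in that direction.} Hence $L_0K'/K'$ is unramified above $\p$, and so is $LK'/K'$. Together with (1), this proves (2). \qed
\end{emp}

\section{Applications}\label{sec.appl}

In this section we take $\Sigma=\emptyset$ and $v_0$ archimedean. A smooth surjective morphism $X\to S$ has $\cO_v^\nr$-points for all $v$, by Hensel's lemma. If its generic fiber is irreducible, then so is $X$.

\begin{corollary}\label{quadratic}
Let $X\to S$ be smooth, separated, surjective and of finite type, with geometrically irreducible generic fiber. Then $X\times_S\Spec R_{K'}\to\Spec R_{K'}$ has a finite \'etale quasi-section for some extension $K'/K$ of degree at most $2$.
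\end{corollary}

\begin{proof}
With $L$ and $K'$ as in \ref{main}, the scheme $\Spec R_{LK'}$ is finite \'etale over $\Spec R_{K'}$ and maps to $X$.
\end{proof}

\begin{corollary}\label{varieties}
Let $V/K$ be a smooth geometrically irreducible variety, and let $T_0$ be the finite set of primes $v$ such that $V(K_v^\nr)=\emptyset$. The closed points of $V$ whose residue field is ramified at no more than five primes outside $T_0$ are Zariski dense.
\end{corollary}

\begin{proof}
The set $T_0$ is finite because its elements ramify in the residue field of any closed point. Let $V^\circ$ be a dense affine open subset of $V$. By the implicit function theorem, $V^\circ(K_v^\nr)\ne\emptyset$ for $v\notin T_0$. Let $S:=\Spec\cO_K\setminus T_0$, and let $X/S$ be an integral projective model of a smooth projective compactification of $V^\circ$. Then $X(\cO_v^\nr)=X(K_v^\nr)\ne\emptyset$ for all $v\in S$. Theorem \ref{main} gives a point in $V^\circ$ with the desired property.
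\end{proof}

\begin{corollary}\label{bertini}
Let $Y\subseteq\mathbb P^r_S$ be a closed subscheme, smooth over $S$ of pure relative dimension $e$. Let $c\le e$, and let $j_1,\dots,j_c$ be positive integers. There exist a finite extension $L/K$, ramified at no more than five points of $S$, and hypersurfaces $H_i\subset\mathbb P^r_{R_L}$ of degree $j_i$, such that $Y_{R_L}\cap H_1\cap\dots\cap H_c$ is smooth over $R_L$ of relative dimension $e-c$.
\end{corollary}

\begin{proof}
The $c$-tuples of hypersurfaces of these degrees are parametrized by a product of projective spaces over $S$. Since $Y/S$ is proper, the tuples which meet $Y$ transversally form an open subscheme $X$. Bertini's theorem over the algebraic closures of the residue fields shows that $X\to S$ is surjective. Apply \ref{main} to $X$.
\end{proof}

\begin{corollary}\label{curves}
Let $g\ge2$. Consider the smooth projective curves of genus $g$ over rings of integers $\cO_L$, where $L/\Q$ is ramified at no more than five prime numbers. Their generic fibers are Zariski dense in the moduli space $M_{g,\Q}$.
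\end{corollary}

\begin{proof}
The Hilbert scheme $X$ of tricanonically embedded smooth curves of genus $g$ is smooth and surjective over $\Z$, with geometrically irreducible fibers \cite{DM}. Its generic fiber maps onto $M_{g,\Q}$. Apply \ref{main} to $X$ and to the preimage of any dense open subset of $M_{g,\Q}$.
\end{proof}

\begin{remark}
Local conditions can be added to each of these statements. Suppose for instance that $K$ is totally real, and that the variety $V$ of \ref{varieties} has points at all real places. Remove one further prime $v_0$ from $S$, and let $\Sigma$ be the set of real places, with $L_v=\mathbb R$. Theorem \ref{main} then gives a point of $V$ over a totally real field ramified at no more than five primes outside $T_0\cup\{v_0\}$.
\end{remark}

\end{document}
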